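\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{The Caffarelli contraction theorem under rough perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brenier map in Caffarelli's contraction theorem remains Lipschitz, with a constant independent of the dimension, when both log-densities are perturbed by H\"older or merely Dini continuous functions. The Dini condition cannot be weakened. For bounded measurable perturbations, the map is H\"older continuous with dimension-free exponent and constant. The proof is a three-point maximum principle in which the Monge-Amp\`ere equation is never differentiated. For the Gaussian source, we also find the best Lipschitz constant for log-Lipschitz perturbations and for Gaussian mixtures.
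\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much regularity a perturbation needs in order to preserve the dimension-free Lipschitz bound in Caffarelli's contraction theorem. We write $\gamma_d$ for the standard Gaussian measure on $\R^d$. The Brenier map from an absolutely continuous probability measure $\mu$ to a probability measure $\nu$ is the $\mu$-a.e.\ unique gradient of a convex function pushing $\mu$ to $\nu$; it exists without moment assumptions \cite{McC95}. Our starting point is the following statement, which Fathi, Gozlan and Prod'homme \cite[Theorem 1]{FGP20} proved by entropic regularization.

\begin{thm}[Caffarelli \cite{Caf00}]\label{thm:CCT}
Let $\mu=e^{V}\gamma_d$ and $\nu=e^{-W}\gamma_d$ be probability measures, with $V$ and $W$ convex. If $\mu$ has a finite second moment and $\nu$ has compact support, the Brenier map from $\mu$ to $\nu$ is $1$-Lipschitz.
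\end{thm}

A Lipschitz map carries Gaussian functional inequalities over to its target \cite{Cor02}, and this has motivated many attempts to relax the convexity assumptions. Colombo, Figalli and Jhaveri \cite{CFJ17} treated compactly supported perturbations under second order bounds. The entropic method was simplified in \cite{CP23} and extended to general moduli of convexity by Gozlan and Sylvestre \cite{GS25}. For Lipschitz perturbations of $V$ and $W$, it controls the Brenier map at large distances only. For maps built from diffusion flows, which are in general not optimal, Lipschitz bounds are known for Gaussian mixtures \cite{MS23}, Lipschitz perturbations \cite{FMS24,BP25} and H\"older perturbations \cite{Ste24,Ste26}.

Fathi, Mikulincer and Shenfeld \cite{FMS24} conjectured a dimension-free bound for the Brenier map under Lipschitz perturbations. Gw\'o\'zd\'z \cite{Gwo26b} recently proved it, allowing perturbations of both marginals, and this is the strongest perturbative result that we know of. For the map from $\gamma_d$ to $e^{-B}\gamma_d$ with $B$ $L$-Lipschitz, the constant in \cite{Gwo26b} is $\exp(4L^2+\log L+O(1))$, against a lower bound $e^{L^2/2}$. Below Lipschitz regularity one has the local theory of the Monge-Amp\`ere equation: bounded densities give H\"older maps \cite{Caf92} and Dini continuous densities give $C^1$ maps \cite{JW07}. These estimates are local and depend on the dimension.

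Our main result gives global and dimension-free estimates in both of these classes. We call \emph{modulus} a concave nondecreasing function $\omega:(0,\infty)\to[0,\infty)$, which need not tend to $0$ at the origin. A measurable function $A:\R^d\to\R$ has modulus $\omega$ if $|A(x)-A(x')|\le\omega(|x-x'|)$ for all $x\ne x'$. We set
\[
I(\omega)=\int_0^1\frac{\omega(\tau)}{\tau}\,d\tau .
\]

\begin{thm}\label{thm:main}
Let $\mu=e^{V-A}\gamma_d$ and $\nu=e^{-W-B}\gamma_d$ be probability measures, where $V:\R^d\to\R$ and $W:\R^d\to\R\cup\{+\infty\}$ are convex and $A,B:\R^d\to\R$ are measurable. In each of the following cases there is a $C^1$ convex function $\phi:\R^d\to\R$ such that $T=\nabla\phi$ pushes $\mu$ to $\nu$ and obeys the stated bounds.
\begin{enumerate}
\item Suppose that $A$ and $B$ have moduli $\omega_A$ and $\omega_B$, and that $\omega=\omega_A+\omega_B$ satisfies $I(\omega)<\infty$. Then, for every $R>0$ such that $2\omega(R)<R^2$,
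\begin{equation}\label{eq:lip1}
\Lip(T)\le\Big(1-\frac{2\omega(R)}{R^2}\Big)^{-1/2}\exp\Big(2\int_0^R\frac{e^{\omega(\tau)}-1}{\tau}\,d\tau\Big).
\end{equation}
Moreover, whenever $0<\ell\le R$, $\omega(\ell)\le1$ and $4\omega(R)\le R^2$,
\begin{equation}\label{eq:lip2}
\Lip(T)\le\exp\Big(\frac{40R}{\ell}+2\int_0^\ell\frac{\omega(\tau)}{\tau}\,d\tau\Big).
\end{equation}
\item Suppose that $\osc A+\osc B\le\delta$ for some $\delta>0$, and let $\alpha_\delta=\max(e^{-\delta},\frac14e^{-\delta/2})$. Then, for all $x,x'\in\R^d$,
\begin{equation}\label{eq:holder}
|T(x)-T(x')|\le16\sqrt{1+\delta}\,\max\big(|x-x'|^{\alpha_\delta},|x-x'|\big).
\end{equation}
\end{enumerate}
\end{thm}

Taking $\omega=0$ in \eqref{eq:lip1} gives back Theorem \ref{thm:CCT}. If $\omega(1)\le1$, one may take $R=3$, and the inequalities $\omega(3\tau)\le3\omega(\tau)$ and $\omega(1)\le I(\omega)$ lead to
\begin{equation}\label{eq:small}
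\Lip(T)\le e^{40I(\omega)}.
\end{equation}
If $A$ and $B$ are $\alpha$-H\"older, $0<\alpha\le1$, with constants adding up to $H$, then
\[
\Lip(T)\le\exp\Big(\frac{40H}{\alpha}+160\,H^{\frac{2}{\alpha(2-\alpha)}}\Big).
\]
This follows from \eqref{eq:small} for $H\le1$, and from \eqref{eq:lip2} with $\ell=H^{-1/\alpha}$ and $R=4H^{1/(2-\alpha)}$ for $H\ge1$. For $\alpha=1$ the exponent is quadratic, as in \cite{Gwo26b}, with a worse numerical factor.

The Dini condition is the exact threshold, and \eqref{eq:small} is optimal up to the constant in the exponent.

\begin{thm}\label{thm:dini}
There is a universal $c_0>0$ with the following property. For every $d\ge2$ and every modulus $\omega$ with $\omega(1)\le1$, there is a function $B$ with modulus $\omega$ such that $e^{-B}\gamma_d$ is a probability measure and the Brenier map $T$ from $\gamma_d$ to $e^{-B}\gamma_d$ satisfies $\Lip(T)\ge e^{c_0I(\omega)}$. In particular, $T$ is not Lipschitz if $I(\omega)=\infty$.
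\end{thm}

Finally, for the Gaussian source we close the gap between the exponents $4L^2$ and $L^2/2$. Let $\Phi$ be the distribution function of $\gamma_1$.

\begin{thm}\label{thm:sharp}
Let $T$ be the Brenier map from $\gamma_d$ to a probability measure $\nu$.
\begin{enumerate}
\item If $\nu=e^{-W-B}\gamma_d$ with $W$ convex and $B$ $L$-Lipschitz, then $\Lip(T)\le2\Phi(L)e^{L^2/2}$.
\item If $\nu=\gamma_d*m$ with $m$ supported in a ball of radius $L$, then $\Lip(T)\le e^{L^2/2}$.
\end{enumerate}
Both constants are attained for every $L\ge0$ and every $d\ge1$.
\end{thm}

To prove Theorem \ref{thm:main}, we bound from below the gap in Jensen's inequality for the Legendre transform $\psi=\phi^*$ along three collinear points. Such gaps are the subject of Korevaar's concavity maximum principle \cite{Kor83} (see also \cite{IL90}). In optimal transport they appear as second differences in \cite{Caf00,Kol11}, and with general weights in \cite{GS25}. Our observation is that letting the three points move independently produces a positive term in the maximum principle. This term absorbs the oscillation of $A$ and $B$, which enter only through their values at three points. The argument of \cite{Gwo26a,Gwo26b} also extracts a positive term, and like ours it uses a Schur complement to remove the dimension. It is based on Bregman divergences, however, and therefore involves $\nabla A$ and $\nabla B$. Theorem \ref{thm:sharp} relies on a different, two-point comparison, which Gw\'o\'zd\'z \cite{Gwo26a} introduced for semi-log-concave targets of bounded diameter and which we extend to nonlinear moduli of convexity.

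In Section \ref{sec:main} we state the two comparison principles and deduce Theorems \ref{thm:main} and \ref{thm:sharp}. Section \ref{sec:proofs} contains the proofs of these principles, of Theorem \ref{thm:dini} and of the technical lemmas.

\section{Jensen gaps and comparison principles}\label{sec:main}

\subsection{Regular pairs and Jensen gaps}

All our measures are of the form
\begin{equation}\label{eq:form}
\mu(dx)=e^{-U_\mu(x)}\,dx,\qquad\nu(dy)=e^{-U_\nu(y)}\mathbf 1_\Omega(y)\,dy,
\end{equation}
where $\Omega$ is open and convex, and the potentials $U_\mu:\R^d\to\R$ and $U_\nu:\Omega\to\R$ are measurable and locally bounded. In Theorem \ref{thm:main}, $\Omega$ is the interior of $\{W<\infty\}$.

We call the pair $(\mu,\nu)$ \emph{regular} if $U_\mu$ is smooth, $\Omega$ is bounded and strictly convex, and $U_\nu$ is smooth in a neighborhood of $\overline\Omega$. For such a pair, the Brenier map $\nabla\phi$ is a smooth diffeomorphism from $\R^d$ onto $\Omega$. This is Caffarelli's regularity theorem \cite{Caf92}, as extended to unbounded domains in \cite[Theorem 1.1]{CF19}; it is elementary for $d=1$. Hence the lower semicontinuous convex function $\psi=\phi^*$ is smooth on $\Omega$, where $\nabla\psi=(\nabla\phi)^{-1}$, $D^2\psi>0$ and
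\begin{equation}\label{eq:MA}
\log\det D^2\psi=U_\mu\circ\nabla\psi-U_\nu.
\end{equation}
The next lemma, proved at the end of the paper, reduces everything to regular pairs.

\begin{lem}\label{lem:approx}
Let $\mu,\nu$ be probability measures as in \eqref{eq:form}. There are regular pairs $(\mu_n,\nu_n)$, with domains satisfying $\overline\Omega_n\subset\Omega$, such that:
\begin{enumerate}
\item their potentials are, up to additive constants, convolutions of $U_\mu$ and $U_\nu$ with even, compactly supported probability densities;
\item if their Brenier maps satisfy $|T_n(x)-T_n(x')|\le\Theta(|x-x'|)$ for a fixed continuous $\Theta$ with $\Theta(0)=0$, then there is a $C^1$ convex function whose gradient pushes $\mu$ to $\nu$ and satisfies the same bound.
\end{enumerate}
\end{lem}

A \emph{configuration} $(y,e,s,t)$ consists of a point $y$, a unit vector $e$ and numbers $s,t>0$. Its endpoints are $y_-=y-se$ and $y_+=y+te$, and it lies in a convex set if they do. We always write
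\[
r=s+t,\qquad h=\frac{2st}{s+t},\qquad\text{so that}\qquad h\le\sqrt{st}\quad\text{and}\quad h\le2\min(s,t)\le r.
\]
The \emph{Jensen gap} of a function $f$ is
\[
J_f(y,e,s,t)=\frac tr f(y_-)+\frac sr f(y_+)-f(y).
\]
It is nonnegative if $f$ is convex, and equals $st/2$ if $f=|\cdot|^2/2$. If $A$ has modulus $\omega_A$, then $|J_A|\le\frac tr\omega_A(s)+\frac sr\omega_A(t)\le\omega_A(h)$. So the measures in Theorem \ref{thm:main} satisfy
\begin{equation}\label{eq:hyp}
J_{U_\mu}\le\frac{st}2+\omega_A(h)\ \text{ in }\R^d,\qquad J_{U_\nu}\ge\frac{st}2-\omega_B(h)\ \text{ in }\Omega,
\end{equation}
with constant moduli in case (2). These inequalities are all we shall use, and they are preserved by convolution. We will also use repeatedly that $\omega(\tau)/\tau$ is nonincreasing for any modulus $\omega$.

\subsection{The three-point comparison}

To a $C^2$ function $k(s,t)$ we associate $K=(s+t)k$ and
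\begin{equation}\label{eq:coeff}
b=\frac{s\partial_sk+t\partial_tk}{st},\qquad\kappa_-=\frac{\partial_s^2K}{t},\qquad\kappa_+=\frac{\partial_t^2K}{s},\qquad\kappa_0=-\frac{(\partial_s-\partial_t)^2K}{r}.
\end{equation}
When the last three numbers are positive, we put
\[
\Gamma=\frac tr\log\frac{\kappa_-}{\kappa_0}+\frac sr\log\frac{\kappa_+}{\kappa_0}.
\]

\begin{defi}[Barrier]
Let $\omega$ be a modulus and $0<r_1\le\infty$. A continuous function $k$ on $\{s,t\ge0,\ s+t\le r_1\}$, vanishing when $st=0$, is a barrier of range $r_1$ if the following holds. At each point with $s,t>0$ and $s+t<r_1$, $k$ is touched from below, locally, by a $C^2$ function whose coefficients at that point satisfy either $\kappa_0\le0$, or
\begin{equation}\label{eq:barrier}
\kappa_0,\kappa_\pm>0,\qquad b\le1,\qquad\Gamma\ge\omega(h)-(1-b^2)\frac{st}2.
\end{equation}
\end{defi}

For a regular pair, the middle point $y$ of a configuration in $\overline\Omega$ belongs to $\Omega$, so $J_\psi$ is well defined with values in $[0,+\infty]$.

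\begin{thm}\label{thm:three}
Let $(\mu,\nu)$ be a regular pair satisfying \eqref{eq:hyp}, and let $k$ be a barrier of range $r_1$ for $\omega=\omega_A+\omega_B$. Assume that $J_\psi\ge k$ for all configurations in $\overline\Omega$ with $r=r_1$ (there are none if $r_1=\infty$). Then $J_\psi\ge k$ for all configurations in $\overline\Omega$ with $r\le r_1$.
\end{thm}

Theorem \ref{thm:CCT} corresponds to $k=st/2$, for which $b=1$ and $\Gamma=0$. Informally, letting $k/(st)$ increase with the scale makes $\Gamma$ positive, of the order of the logarithmic growth rate. We need a rate of order $\omega(\tau)$ at scale $\tau$, and the Dini integral is the total loss over all scales. We now make this precise, taking Theorem \ref{thm:three} for granted.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:approx}, we may assume that $(\mu,\nu)$ is a regular pair satisfying \eqref{eq:hyp}. Note that if $J_\psi\ge c\,st/2$ for all sufficiently short configurations, with $c>0$, then $D^2\psi\ge c\,\mathrm{Id}$ and so $\Lip(T)\le1/c$.

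\smallskip
\emph{Step 1: proof of \eqref{eq:lip1}.} For the moment $\omega$ is an arbitrary modulus. Let $b_\infty=(1-2\omega(R)/R^2)^{1/2}$ and $k=F(st)/2$, where $F(0)=0$ and
\[
F'(\rho^2)=b_\infty\exp\Big(-2\int_{\min(\rho,R)}^R\frac{e^{\omega(\tau)}-1}{\tau}\,d\tau\Big),\qquad\rho>0.
\]
The function $F$ is convex. Let us check that $k$ is a barrier of infinite range. Write $\rho=\sqrt{st}$. If $\rho<R$, then $k$ is $C^2$ near $(s,t)$, with $b=F'\le1$ and
\[
\kappa_-=F'+\frac{rt}2F'',\qquad\kappa_+=F'+\frac{rs}2F'',\qquad\kappa_0=F'-\frac{(t-s)^2}2F''\le F'.
\]
Put $\ep=stF''/F'=e^{\omega(\rho)}-1$. The function $z\mapsto\log(1+\ep/z)$ is convex, so when $\kappa_0>0$,
\[
\Gamma\ge\frac tr\log\Big(1+\frac{\ep r}{2s}\Big)+\frac sr\log\Big(1+\frac{\ep r}{2t}\Big)\ge\log\Big(1+\frac{\ep r^2}{4st}\Big)\ge\omega(\rho)\ge\omega(h).
\]
If $\rho\ge R$, then $k$ is touched from below by $b_\infty st/2$ plus a constant. For this function $b=b_\infty$ and $\kappa_\pm=\kappa_0=b_\infty$, so $\Gamma=0$. Then \eqref{eq:barrier} holds because
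\[
(1-b_\infty^2)\frac{\rho^2}2=\omega(R)\frac{\rho^2}{R^2}\ge\omega(\rho)\ge\omega(h).
\]
Theorem \ref{thm:three} gives $J_\psi\ge F(st)/2$. If $I(\omega)<\infty$, then $F'(0^+)>0$ and $F(st)\ge F'(0^+)st$, which proves \eqref{eq:lip1}.

\smallskip
\emph{Step 2: long configurations.} Let $\omega$ still be arbitrary, and suppose that $4\omega(R)\le R^2$. Then $b_\infty\ge1/\sqrt2$, and Step 1 gives $J_\psi\ge(st-R^2)/(2\sqrt2)$. Hence
\begin{equation}\label{eq:mid}
J_\psi\ge r^2/16\qquad\text{if }s=t\text{ and }r\ge4R.
\end{equation}
For fixed endpoints, $J_\psi$ is a nonnegative concave function of the middle point. It is thus at least $2\min(s,t)/r\ge2st/r^2$ times its value at the midpoint. For configurations in $\overline\Omega$ we obtain
\begin{equation}\label{eq:long}
J_\psi\ge st/8\qquad\text{if }r\ge4R.
\end{equation}

\smallskip
\emph{Step 3: proof of \eqref{eq:lip2}.} Let $1/c$ be the right-hand side of \eqref{eq:lip2}. Set $\beta=2/\ell$, $N=R/\ell\ge1$, $\omega_1=\min(\omega,1)$, $S(z)=\sinh(z)/z$, and
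\[
f(r)=\exp\Big(2\int_0^r\omega_1(\tau)\beta\coth(\beta\tau)\,d\tau\Big),\qquad a=c\,f(r)S(\beta r)S(\beta s)S(\beta t).
\]
We claim that $k=a\,st/2$ is a barrier of range $4R$. For $r\le4R$ we have $\beta r\le8N$. The inequalities $1\le S(z)\le e^z$ and $0\le zS'(z)/S(z)=z\coth z-1\le z$ give
\[
c\le a\le c\exp\Big(2\int_0^{4R}\frac{\omega_1(\tau)}\tau\,d\tau+4\beta r\Big)\le16N^2e^{-8N},
\]
and
\[
a\le b=a+\tfrac12(s\partial_sa+t\partial_ta)\le2(1+\beta r)a\le288N^3e^{-8N}\le\tfrac14.
\]
Next, $K=P(r)\sinh(\beta s)\sinh(\beta t)$, where $P$ is a positive multiple of $f(r)\sinh(\beta r)$. Its derivative $P'=\beta(1+2\omega_1)\coth(\beta r)P$ is a positive multiple of $(1+2\omega_1)f\cosh(\beta r)$, so $P$ is convex. Replacing $P$ by its tangent line at the point under consideration, we get a smooth function touching $k$ from below. It has the same $b$, and
\[
\kappa_0=\frac{2\beta^2P}{r}\cosh(\beta(t-s)),\qquad\kappa_-\ge\frac{2\beta P'}{t}\sinh(\beta t)\cosh(\beta s).
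\]
Since $\tanh(z)/z$ decreases, $|t-s|\le\max(s,t)$ and $\beta\min(s,t)\ge h/\ell$, it follows that
\[
\frac{\kappa_-}{\kappa_0}\ge(1+2\omega_1(r))\,\frac{r\tanh(\beta t)}{t\tanh(\beta r)}\,\frac{\cosh(\beta s)\cosh(\beta t)}{\cosh(\beta(t-s))}\ge(1+2\omega_1(h))\cosh(h/\ell).
\]
By symmetry the same bound holds for $\kappa_+/\kappa_0$. The right-hand side is at least $e^{\omega(h)}$. Indeed, if $\omega(h)\le1$, then $e^{\omega(h)}\le1+2\omega(h)$. Otherwise $h>\ell$, so $\omega(h)\le h/\ell$ and $e^{\omega(h)}\le2\cosh(h/\ell)$. Thus $\Gamma\ge\omega(h)$, and the claim follows.

As $k\le st/8$, the boundary condition at $r=4R$ is given by \eqref{eq:long}. Theorem \ref{thm:three} yields $J_\psi\ge k\ge c\,st/2$ for $r\le4R$, which proves \eqref{eq:lip2}.

\smallskip
\emph{Step 4: proof of \eqref{eq:holder}.} We may take $\omega\equiv\delta$ and $R=2\sqrt\delta$. Write $\alpha=\alpha_\delta$, $p=1+1/\alpha\ge2$, $r_1=4R$ and $z=4st/r^2\in(0,1]$. Let $n=1$ if $\alpha=e^{-\delta}$, and $n=3/2$ otherwise. For $r\le r_1$, define
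\[
k=\frac{st}{4p}\Big(\frac r{r_1}\Big)^{p-2}z^{n-1}.
\]
Then $k\le st/8$, and $b=pk/(st)\le1/4$ by homogeneity. Also $K=Cr^q(st)^n$ with $C>0$ and $q=p+1-2n\ge1$. With $M=2nCr^{q-1}(st)^{n-1}$, differentiation and the inequality $\min(s,t)/r\ge z/4$ give
\[
\kappa_\pm\ge M\Big(q+\frac{q(q-1)z}{8n}\Big),\qquad\kappa_0=M\Big(1-2(n-1)\Big(\frac1z-1\Big)\Big).
\]
If $n=1$, then $\kappa_\pm/\kappa_0\ge q=e^\delta$. If $n=3/2$, then $q+1=4e^{\delta/2}$ and $\kappa_0=M(2-1/z)\le Mz$. So, wherever $\kappa_0>0$,
\[
\frac{\kappa_\pm}{\kappa_0}\ge q+\frac{q(q-1)}{12}\ge\frac{(q+1)^2}{12}\ge e^\delta.
\]
In both cases $k$ is a barrier of range $r_1$. By \eqref{eq:long} and Theorem \ref{thm:three}, $J_\psi\ge k$ for $r\le r_1$.

Given $x\ne x'$, consider the configuration with endpoints $T(x),T(x')$ and $s=t$, so that $r=|T(x)-T(x')|$. By convexity of $\psi$,
\[
J_\psi\le\tfrac14\langle x-x',T(x)-T(x')\rangle\le\tfrac14r|x-x'|.
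\]
If $r\ge r_1$, then \eqref{eq:mid} gives $r\le4|x-x'|$. If $r\le r_1$, then $J_\psi\ge k$ gives $r\le r_1^{1-\alpha}(4p)^\alpha|x-x'|^\alpha$. Since $r_1=8\sqrt\delta$ and $p^\alpha\le2$, we obtain \eqref{eq:holder}.
\end{proof}

\subsection{The two-point comparison for the Gaussian source}

When $\mu=\gamma_d$, the Brenier map can be compared with a one-dimensional model without any loss, in the manner of Andrews and Clutterbuck \cite{AC11}. For $w$ linear and $D<\infty$, the following theorem is due to Gw\'o\'zd\'z \cite{Gwo26a}.

\begin{thm}\label{thm:two}
Let $0<D\le\infty$, and let $w:[0,D/2)\to\R$ be continuous and convex, with $w(0)\le0$. Put $\bar U(s)=\int_0^sw$, and assume that $Z=\int_0^{D/2}e^{-\bar U}$ is finite. Let $\nu$ be a probability measure as in \eqref{eq:form}, with $\operatorname{diam}\Omega\le D$ and $U_\nu$ locally Lipschitz. Suppose that, for all $y,y'\in\Omega$ outside a null set,
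\begin{equation}\label{eq:w}
\langle\nabla U_\nu(y)-\nabla U_\nu(y'),y-y'\rangle\ge2|y-y'|\,w\Big(\frac{|y-y'|}2\Big).
\end{equation}
Then the Brenier map from $\gamma_d$ to $\nu$ is $\sqrt{2/\pi}\,Z$-Lipschitz.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use Theorem \ref{thm:two} with $D=\infty$. In case (1), \eqref{eq:w} holds with $w(s)=s-L$, and then $Z=\sqrt{2\pi}\,\Phi(L)e^{L^2/2}$.

In case (2), we may center the ball at the origin. Up to a constant, $U_\nu=|y|^2/2-\Lambda$ with $\Lambda(y)=\log\int e^{\langle y,z\rangle-|z|^2/2}\,m(dz)$. For a unit vector $e$, the function $j(\tau)=\partial_e\Lambda(y+\tau e)$ and its derivative are the mean and the variance of a random variable with values in $[-L,L]$. Hence $j'\le L^2-j^2$. Unless $j$ is constant, we have $|j|<L$ and $(\operatorname{artanh}(j/L))'\le L$. In either case,
\[
j(s)-j(-s)\le L\sup_{a\in\R}\big(\tanh(a+Ls)-\tanh(a-Ls)\big)=2L\tanh(Ls).
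\]
So \eqref{eq:w} holds with the convex function $w(s)=s-L\tanh(Ls)$, and
\[
Z=\int_0^\infty e^{-s^2/2}\cosh(Ls)\,ds=\sqrt{\pi/2}\,e^{L^2/2}.
\]

For equality, take $W$ constant and $B(y)=-L|y_1|$ in case (1), and $m=\frac12(\delta_{Le_1}+\delta_{-Le_1})$ in case (2). Then $\nu$ is the product of $(2Z)^{-1}e^{-\bar U(|y_1|)}dy_1$ and $\gamma_{d-1}$. The Brenier map acts on the first coordinate by the increasing rearrangement, which fixes $0$ and has derivative $2Z/\sqrt{2\pi}$ there.
\end{proof}

We close this section with some questions. We do not know the best power of $H$ for large H\"older perturbations, nor the best exponent in \eqref{eq:holder}. The proof of Theorem \ref{thm:two} uses the linearity of $\nabla U_\mu$, and we do not know whether the constants of Theorem \ref{thm:sharp} remain valid for all sources $e^V\gamma_d$. It would also be useful to have a version of Theorem \ref{thm:three} for the entropic potentials of \cite{FGP20,CP23}, uniform in the regularization parameter.

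\section{Proofs}\label{sec:proofs}

The main ingredient of Theorem \ref{thm:three} is the following pointwise lemma. It says that $\nabla\psi$ sends an extremal configuration to a dilated copy of itself, and that the directions orthogonal to the configuration contribute to $\log\det D^2\psi$ with a favorable sign. The harmonic mean of matrices in the last part of the proof is a standard device in convexity maximum principles; see \cite{ALL97}.

\begin{lem}\label{lem:contact}
Let $\psi$ be smooth on an open convex set, with $D^2\psi>0$. Suppose that $J_\psi-k$ has a local minimum at the configuration $(y,e,s,t)$, where $k$ is $C^2$ near $(s,t)$. Then the coefficients \eqref{eq:coeff} satisfy $b>0$ and $\kappa_0>0$, and
\begin{equation}\label{eq:aligned}
\nabla\psi(y_-)=\nabla\psi(y)-bse,\qquad\nabla\psi(y_+)=\nabla\psi(y)+bte.
\end{equation}
If moreover $\kappa_\pm>0$, then $J_{\log\det D^2\psi}(y,e,s,t)\ge\Gamma$.
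\end{lem}

\begin{proof}
Parametrize configurations by $y_-$, $y_+$ and $\lambda=s/r$. Then $y=(1-\lambda)y_-+\lambda y_+$, $r=|y_+-y_-|$ and
\[
J_\psi-k=(1-\lambda)\psi(y_-)+\lambda\psi(y_+)-\psi(y)-k(\lambda r,(1-\lambda)r).
\]
The derivative of $k(\lambda r,(1-\lambda)r)$ in $r$ is $bst/r$. Stationarity in $y_-$ and $y_+$ therefore gives \eqref{eq:aligned}, and $b>0$ by strict convexity of $\psi$.

After a translation and the subtraction of an affine function, we may assume that $y=0$ and $\nabla\psi(0)=0$. By \eqref{eq:aligned}, $\nabla\psi$ is then a multiple of $e$ at each of the three points. Let $\eta$ be the value of the local minimum. For collinear points $(z_-,z,z_+)$ close to $(y_-,y,y_+)$, put $s'=\langle z-z_-,e\rangle$ and $t'=\langle z_+-z,e\rangle$. These numbers are obtained from $|z-z_-|$ and $|z_+-z|$ by multiplying by a common factor, at most $1$ and close to $1$. This leaves the weights in $J_\psi$ unchanged, and does not increase $k$ because $b>0$. Hence
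\begin{equation}\label{eq:local}
t'\psi(z_-)+s'\psi(z_+)-(s'+t')\psi(z)\ge K(s',t')+\eta(s'+t'),
\end{equation}
with equality at $(y_-,y,y_+)$.

Let $G_-,G_0,G_+$ be the Hessians of $\psi$ at $y_-,y,y_+$, and let $H_-,H_0,H_+$ be the restrictions of these quadratic forms to $e^\perp$. Let $g_i=\det G_i/\det H_i>0$ be the Schur complements. (If $d=1$, set $\det H_i=1$.)

We first vary the points along $e$. Let $m(\tau)=\inf_{\zeta\perp e}\psi(\tau e+\zeta)$, the infimum being taken within the domain of $\psi$. For $\tau=-s,0,t$, it is attained at the critical point $\zeta=0$. By the implicit function theorem, the minimizer is a smooth function of $\tau$ near these three values, and
\[
m''(-s)=g_-,\qquad m''(0)=g_0,\qquad m''(t)=g_+.
\]
Given $(\tau_-,\tau,\tau_+)$ close to $(-s,0,t)$, let $z_\pm$ be the minimizers of $\psi$ on the hyperplanes $\langle\cdot,e\rangle=\tau_\pm$, and let $z$ be the point of $[z_-,z_+]$ with $\langle z,e\rangle=\tau$. Since $\psi(z)\ge m(\tau)$, \eqref{eq:local} gives
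\begin{multline*}
(\tau_+-\tau)m(\tau_-)+(\tau-\tau_-)m(\tau_+)-(\tau_+-\tau_-)m(\tau)\\
\ge K(\tau-\tau_-,\tau_+-\tau)+\eta(\tau_+-\tau_-),
\end{multline*}
with equality at $(-s,0,t)$. Comparing second derivatives in each of the three variables separately, we get
\begin{equation}\label{eq:longitudinal}
g_-\ge\kappa_-,\qquad g_+\ge\kappa_+,\qquad g_0\le\kappa_0.
\end{equation}
In particular $\kappa_0>0$.

We now vary the points orthogonally to $e$. Let $M=(1-\lambda)H_-^{-1}+\lambda H_+^{-1}$ and $\xi\in e^\perp$. The points $z_\pm=y_\pm+\ep H_\pm^{-1}\xi$ and $z=\ep M\xi$ are collinear, with $s'=s$ and $t'=t$. The terms of order $\ep^2$ in \eqref{eq:local} give $\langle M\xi,\xi\rangle\ge\langle H_0M\xi,M\xi\rangle$. Thus $H_0\le M^{-1}$, and by concavity of $\log\det$,
\[
\log\det H_0\le-\log\det M\le(1-\lambda)\log\det H_-+\lambda\log\det H_+.
\]
Together with \eqref{eq:longitudinal} and $\det G_i=g_i\det H_i$, this proves the last assertion.
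\end{proof}

The next lemma keeps extremal points away from the boundary.

\begin{lem}\label{lem:boundary}
Let $(\mu,\nu)$ be a regular pair. If $y_n,y_n'\in\Omega$ converge to distinct points $y\in\partial\Omega$ and $y'\in\overline\Omega$, then $\langle\nabla\psi(y_n),y_n-y_n'\rangle\to+\infty$.
\end{lem}

\begin{proof}
Let $x_n=\nabla\psi(y_n)$. Since $\nabla\phi$ is continuous with values in $\Omega$, we have $|x_n|\to\infty$. By strict convexity, $(y+y')/2\in\Omega$. So for some $\ep>0$ and all large $n$, the points $z_n=(y_n+y_n')/2+\ep x_n/|x_n|$ stay in a compact subset of $\Omega$. Monotonicity of $\nabla\psi$ gives
\[
\tfrac12\langle x_n,y_n-y_n'\rangle-\ep|x_n|=\langle x_n,y_n-z_n\rangle\ge\langle\nabla\psi(z_n),y_n-z_n\rangle,
\]
and the right-hand side is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
It suffices to show that $J_\psi\ge\theta k$ for each $\theta\in(0,1)$. Suppose instead that $J_\psi-\theta k$ has a negative infimum over the configurations in $\overline\Omega$ with $r\le r_1$. Recall that $\Omega$ is bounded, $J_\psi\ge0$, and $k$ is continuous and vanishes when $st=0$. So $s$ and $t$ stay away from $0$ along a minimizing sequence, and a subsequence converges to a configuration $(y,e,s,t)$ in $\overline\Omega$. The function $\psi$ is continuous at $y\in\Omega$ and lower semicontinuous at $y_\pm$. Hence this configuration is a minimizer, and $\psi(y_\pm)<\infty$. The assumption at $r=r_1$ forces $r<r_1$. Let $\tilde k$ touch $k$ from below at $(s,t)$, as in the definition of a barrier. Then $J_\psi-\theta\tilde k$ has a local minimum at the same configuration.

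Suppose that $y_+\in\partial\Omega$. The convex, lower semicontinuous function $\tau\mapsto\psi(y+\tau e)$ is continuous on $[0,t]$, and by Lemma \ref{lem:boundary} its derivative tends to $+\infty$ as $\tau\uparrow t$. The weights in $J_\psi$ and the function $\tilde k$ are $C^1$ in $t$. Decreasing $t$ slightly would therefore decrease $J_\psi-\theta\tilde k$, which is impossible. So $y_+\in\Omega$, and likewise $y_-\in\Omega$.

Let $b,\kappa_\pm,\kappa_0$ be the coefficients of $\tilde k$. Passing to $\theta\tilde k$ multiplies them by $\theta$ and leaves $\Gamma$ unchanged. By Lemma \ref{lem:contact}, $b>0$ and $\kappa_0>0$, so \eqref{eq:barrier} holds. Using that lemma again, then \eqref{eq:MA} and \eqref{eq:hyp}, we find
\begin{align*}
\Gamma&\le J_{\log\det D^2\psi}(y,e,s,t)
=J_{U_\mu}(\nabla\psi(y),e,\theta bs,\theta bt)-J_{U_\nu}(y,e,s,t)\\
&\le\omega_A(\theta bh)+\omega_B(h)-(1-\theta^2b^2)\frac{st}2
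<\omega(h)-(1-b^2)\frac{st}2.
\end{align*}
This contradicts \eqref{eq:barrier}.
\end{proof}

We turn to Theorem \ref{thm:two}. Define an increasing $C^2$ function $\sigma:[0,D/2)\to[0,\infty)$ by $\Phi(\sigma(s))=\frac12+\frac1{2Z}\int_0^se^{-\bar U}$. It satisfies
\begin{equation}\label{eq:sigma}
\sigma(0)=0,\qquad\frac1{\sigma'(0)}=\sqrt{\frac2\pi}\,Z,\qquad\frac{\sigma''}{\sigma'}=\sigma\sigma'-w.
\end{equation}
The following fact is what allows the two-point argument of \cite{Gwo26a} to work for a nonlinear $w$.

\begin{lem}\label{lem:convex}
The function $\sigma$ is convex.
\end{lem}

\begin{proof}
Otherwise there are $0<s_1<s_2<s_3<D/2$ and an affine function $l(s)=as+c$ such that $\sigma-l$ has signs $-,+,-$ at these points. Here $a>0$, since $\sigma$ increases. The function $\Delta=\Phi\circ\sigma-\Phi\circ l$ has the same signs at these points, and its limit at $D/2$ is nonnegative. Hence $\Delta'$ has signs $+,-,+$ at some points $t_1<t_2<t_3$, with $t_1>s_1$.

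For a suitable constant $C$, $\Delta'$ has the sign of $g=l^2/2-\bar U+C$. So $g'=al-w$ is negative at some point of $(t_1,t_2)$ and positive at a later point. Being concave, $g'$ is then negative on $[0,t_1]$. It follows that $g>0$ on $[0,t_1]$, whence $\Delta(0)<\Delta(s_1)<0$, that is, $c>0$. But then $g'(0)=ac-w(0)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Convolution with an even density preserves \eqref{eq:w} and changes $|x|^2/2$ by a constant. By Lemma \ref{lem:approx}, we may thus assume that $(\gamma_d,\nu)$ is regular and $\operatorname{diam}\Omega<D$. For distinct $y,y'\in\Omega$, write
\[
v=y-y'=2se,\quad s>0,\quad|e|=1,\qquad u=\nabla\psi(y)-\nabla\psi(y').
\]
We show that $\langle u,e\rangle\ge2\sigma(s)$. By Lemma \ref{lem:convex} this implies $|u|\ge\sigma'(0)|v|$, which is the claim.

Suppose that $\inf(\langle u,e\rangle-2\sigma(s))=-2\eta<0$. Since $\langle u,e\rangle>0$ and $\sigma(0)=0$, a minimizing sequence stays away from the diagonal. By Lemma \ref{lem:boundary}, applied to each of the two points, it also stays away from $\partial\Omega$. So the infimum is attained at some $(y,y')$, where $\langle u,e\rangle=2(\sigma(s)-\eta)>0$. This pair also minimizes $\langle u,v\rangle-Q(v)$, where $Q(v)=2|v|(\sigma(|v|/2)-\eta)$. There, the first two radial derivatives of $Q$ are $2(\sigma-\eta)+2s\sigma'$ and $2\sigma'+s\sigma''$. Both are positive, so $D^2Q(v)\ge0$.

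Let $G=D^2\psi(y)$, $G'=D^2\psi(y')$ and $u_\perp=u-\langle u,e\rangle e$. Stationarity gives
\[
Gv=G'v=q,\qquad\text{where }q=\nabla Q(v)-u=2s\sigma'e-u_\perp.
\]
Thus $\langle Ge,e\rangle=\langle G'e,e\rangle=\sigma'$, and $q^\perp$ is the orthogonal complement of $e$ for both $G$ and $G'$. The second variation in a direction $(\xi,\xi')$ gives
\begin{multline}\label{eq:second}
D^3\psi(y)[v,\xi,\xi]-D^3\psi(y')[v,\xi',\xi']\\
\ge D^2Q(v)[\xi-\xi',\xi-\xi']-2\langle G\xi-G'\xi',\xi-\xi'\rangle.
\end{multline}
For $\xi_1=-\xi_1'=e/\sqrt{\sigma'}$, the right-hand side equals $4s\sigma''/\sigma'$. Choose a basis $\xi_2,\dots,\xi_d$ of $q^\perp$ which is $G$-orthonormal and $G'$-orthogonal. Let $\xi_i'=\xi_i/\lambda_i$, where $\lambda_i=\langle G'\xi_i,\xi_i\rangle^{1/2}$. Then
\[
\langle G\xi_i-G'\xi_i',\xi_i-\xi_i'\rangle=-(1-\lambda_i)^2/\lambda_i\le0,
\]
so the right-hand side of \eqref{eq:second} is nonnegative for these directions. We have $\sum_i\xi_i\otimes\xi_i=G^{-1}$ and $\sum_i\xi_i'\otimes\xi_i'=(G')^{-1}$. Summing \eqref{eq:second} over $i$, and using the derivative of \eqref{eq:MA} and then \eqref{eq:w}, we obtain
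\begin{align*}
4s\frac{\sigma''}{\sigma'}&\le\big\langle\nabla\log\det D^2\psi(y)-\nabla\log\det D^2\psi(y'),v\big\rangle\\
&=\langle u,q\rangle-\langle\nabla U_\nu(y)-\nabla U_\nu(y'),v\rangle
\le4s(\sigma-\eta)\sigma'-|u_\perp|^2-4sw(s).
\end{align*}
As $\eta\sigma'>0$, this contradicts \eqref{eq:sigma}.
\end{proof}

The example for Theorem \ref{thm:dini} accumulates small area-preserving stretchings at successive scales. That a continuous right-hand side in the Monge-Amp\`ere equation need not give a bounded Hessian goes back to Wang \cite{Wan95}.

\begin{proof}[Proof of Theorem \ref{thm:dini}]
By taking products with $\gamma_{d-2}$, it is enough to treat $d=2$. Below, $C$ denotes universal constants and $c\in(0,1/2]$ is a sufficiently small universal constant. Fix a smooth function $\chi$, compactly supported in the open unit disc and equal to $1$ for $|y|\le1/2$. For $n\ge0$, set
\[
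\ep_n=c\,\omega(8^{-n})\le\ep_0\le c,\qquad E_n=\sum_{j<n}\ep_j,\qquad M_n=\operatorname{diag}(e^{E_n/2},e^{-E_n/2}),
\]
and $N_n=4^nM_n$. Define
\[
\zeta_n(y)=\tfrac12\chi(y)\big((e^{\ep_n}-1)y_1^2+(e^{-\ep_n}-1)y_2^2\big),\qquad
\psi(y)=\frac{|y|^2}2+\sum_{n\ge0}16^{-n}\zeta_n(N_ny).
\]
We have $\|\zeta_n\|_{C^3}\le C\ep_n$, $\|M_n\|\le2^n$ and $\|N_n\|\le8^n$, so the series converges in $C^1$.

The ellipses $\mathcal E_n=\{|N_ny|<1\}$ decrease to $\{0\}$, and $|N_ny|<1/2$ on the closure of $\mathcal E_{n+1}$. There, the $n$-th term of the series is a quadratic form with Hessian $M_{n+1}^2-M_n^2$. Therefore, on $\mathcal E_n\setminus\mathcal E_{n+1}$,
\begin{equation}\label{eq:shell}
\psi(y)=\tfrac12|M_ny|^2+16^{-n}\zeta_n(N_ny),\qquad D^2\psi(y)=M_n\big(\mathrm{Id}+D^2\zeta_n(N_ny)\big)M_n.
\end{equation}
For small $c$, the $C^1$ function $\psi$ is thus smooth with positive definite Hessian away from $0$, and it equals $|y|^2/2$ outside the unit disc. So $\nabla\psi$ is a homeomorphism of $\R^2$. By a change of variables, its inverse $T$ is the Brenier map from $\gamma_2$ to the probability measure $e^{-B}\gamma_2$, where
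\[
B=B_0-\sum_{n\ge0}f_n,\qquad B_0(y)=\frac{|\nabla\psi(y)|^2-|y|^2}2,\qquad f_n(y)=\log\det\big(\mathrm{Id}+D^2\zeta_n(N_ny)\big).
\]
We used here that $\det M_n=1$ and that $f_n$ vanishes outside $\mathcal E_n\setminus\mathcal E_{n+1}$.

Let us check the modulus of $B$. Since $|f_n|\le C\ep_n$ and $|\nabla f_n|\le C8^n\ep_n$,
\[
|f_n(y)-f_n(y')|\le Cc\,\omega(8^{-n})\min(1,8^n|y-y'|)\le Cc\,\omega(|y-y'|),
\]
and for given $y,y'$ at most two indices $n$ contribute. On $\mathcal E_n\setminus\mathcal E_{n+1}$, \eqref{eq:shell} gives $|\nabla\psi|\le C2^{-n}$ and $\|D^2\psi-\mathrm{Id}\|\le C\ep_0(n+1)e^{n/2}$. Also $|\nabla\psi-y|\le C\ep_0$ everywhere. Hence
\[
|\nabla B_0|=|(D^2\psi-\mathrm{Id})\nabla\psi+\nabla\psi-y|\le C\ep_0\qquad\text{away from }0.
\]
As $B_0$ is continuous and vanishes outside the unit disc,
\[
|B_0(y)-B_0(y')|\le C\ep_0\min(1,|y-y'|)\le Cc\,\omega(|y-y'|).
\]
So $B$ has modulus $\omega$ once $c$ is small enough.

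Finally, $D^2\psi=M_n^2$ on $\partial\mathcal E_n$, so $\Lip(T)\ge e^{E_n}$ for every $n$. Since $\sum_{n\ge0}\omega(8^{-n})\ge I(\omega)/\log8$, the theorem holds with $c_0=c/\log8$.
\end{proof}

It remains to justify the reduction to regular pairs.

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Let $C_n$ be nonempty compact convex sets increasing to $\Omega$. For $\ep_n>0$ small enough, the set
\[
\Omega_n=\{y:\operatorname{dist}(y,C_n)+\ep_n^2|y|^2<\ep_n\}
\]
contains $C_n$ and has compact closure in $\Omega$. It is strictly convex, being a sublevel set of a strictly convex function. Let $\chi_n$ be a smooth even probability density supported in a centered ball of radius less than $\min(1/n,\frac12\operatorname{dist}(\Omega_n,\Omega^c))$. Let $\mu_n$ and $\nu_n$ have densities proportional to $e^{-U_\mu*\chi_n}$ and $e^{-U_\nu*\chi_n}\mathbf 1_{\Omega_n}$. By Jensen's inequality, these two functions have integrals at most $1$, so $(\mu_n,\nu_n)$ is a regular pair. They converge almost everywhere to the densities of $\mu$ and $\nu$. By the lemmas of Fatou and Scheff\'e, $\mu_n\to\mu$ and $\nu_n\to\nu$ in total variation.

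Now suppose that the maps $T_n=\nabla\phi_n$ satisfy the bound in (2), and normalize $\phi_n(0)=0$. There is a ball to which all $\mu_n$ and all $\nu_n$ give mass greater than $1/2$. Each $T_n$ sends some point of this ball into the ball, so the sequence $(T_n)$ is locally bounded. By the Arzel\`a-Ascoli theorem, a subsequence of $(\phi_n)$ converges in $C^1_{\mathrm{loc}}$ to a convex function $\phi$. Its gradient satisfies the same bound, and passing to the limit in $(T_n)_\#\mu_n=\nu_n$ gives $\nabla\phi_\#\mu=\nu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL97} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997).

\bibitem{AC11} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{BP25} G. Brigati and F. Pedrotti, \emph{Heat flow, log-concavity, and Lipschitz transport maps}, Electron. Commun. Probab. \textbf{30} (2025).

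\bibitem{Caf92} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{Caf00} L. A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000); erratum, \textbf{225} (2002).

\bibitem{CP23} S. Chewi and A.-A. Pooladian, \emph{An entropic generalization of Caffarelli's contraction theorem via covariance inequalities}, C. R. Math. \textbf{361} (2023).

\bibitem{CFJ17} M. Colombo, A. Figalli and Y. Jhaveri, \emph{Lipschitz changes of variables between perturbations of log-concave measures}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem{Cor02} D. Cordero-Erausquin, \emph{Some applications of mass transport to Gaussian-type inequalities}, Arch. Ration. Mech. Anal. \textbf{161} (2002).

\bibitem{CF19} D. Cordero-Erausquin and A. Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. \textbf{39} (2019).

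\bibitem{FGP20} M. Fathi, N. Gozlan and M. Prod'homme, \emph{A proof of the Caffarelli contraction theorem via entropic regularization}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem{FMS24} M. Fathi, D. Mikulincer and Y. Shenfeld, \emph{Transportation onto log-Lipschitz perturbations}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{GS25} N. Gozlan and M. Sylvestre, \emph{Global regularity estimates for optimal transport via entropic regularisation}, arXiv:2501.11382.

\bibitem{Gwo26a} M. Gw\'o\'zd\'z, \emph{Dimension-free Lipschitz bounds for Brenier maps to compact log-concave targets}, arXiv:2608.15906.

\bibitem{Gwo26b} M. Gw\'o\'zd\'z, \emph{Caffarelli estimates under Lipschitz perturbations}, arXiv:2609.04052.

\bibitem{IL90} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990).

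\bibitem{JW07} H.-Y. Jian and X.-J. Wang, \emph{Continuity estimates for the Monge-Amp\`ere equation}, SIAM J. Math. Anal. \textbf{39} (2007).

\bibitem{Kol11} A. V. Kolesnikov, \emph{Mass transportation and contractions}, arXiv:1103.1479.

\bibitem{Kor83} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. \textbf{32} (1983).

\bibitem{McC95} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995).

\bibitem{MS23} D. Mikulincer and Y. Shenfeld, \emph{On the Lipschitz properties of transportation along heat flows}, arXiv:2201.01382.

\bibitem{Ste24} A. St\'ephanovitch, \emph{Smooth transport map via diffusion process}, arXiv:2411.10235.

\bibitem{Ste26} A. St\'ephanovitch, \emph{Lipschitz regularity in flow matching and diffusion models: sharp sampling rates and functional inequalities}, arXiv:2604.06065.

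\bibitem{Wan95} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. \textbf{123} (1995).

\end{thebibliography}

\end{document}
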